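\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\D}{\mathcal E}
\newcommand{\G}{\mathcal G}
\newcommand{\T}{\mathcal T}
\newcommand{\one}{\mathbf 1}
\newcommand{\PGD}{P_{\mathrm{GD}}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Rapid Mixing for Colorings of Random Graphs down to the Clustering Threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the single-site Glauber dynamics for proper $q$-colorings of $\G(n,d/n)$ mixes in polynomial time from every initial coloring, with high probability, when $d$ is a large constant and $q\ge d/(\ln d-13\ln\ln d)$. The best previous conditions were $q\ge(1+\eta)d$, due to Li and Yang, and $q\ge d+d^{1/2+\eta}$, due to Schiller. Our condition is optimal to leading order. For $q\le d^2$ we bound the relaxation time by $n^{1+o_d(1)}$ and the mixing time by $n^{2+o_d(1)}$.

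The proof has three steps. First, we show that the second-difference terms in the Bochner identity pay for the configurations in which a vertex has few available colors. Second, we bound the remaining terms one color at a time, which gives covariance decay on the low-degree part of the graph. Finally, we add the high-degree vertices by an induction over scales.
\end{abstract}

\maketitle

\section{Introduction}

A proper $q$-coloring of a graph $G=(V,E)$ is a map $\sigma:V\to[q]$ that gives different colors to adjacent vertices. The \emph{Glauber dynamics} $\PGD$ picks a uniformly random vertex and gives it a uniformly random color among those absent from its neighborhood. We ask for which $q$ this chain mixes in polynomial time on the Erd\H os--R\'enyi graph $\G(n,d/n)$, where $d$ is a large constant.

Two scales are relevant. At $q\approx d$, colorings of the regular tree lose Gibbs uniqueness \cite{Jon}. At $q\approx d/\ln d$, the set of colorings of the random graph breaks into clusters. Achlioptas and Coja-Oghlan \cite{AC} proved that it shatters when $(1+\eta)q\ln q\le d\le(2-\eta)q\ln q$ and $q$ is large, and Molloy \cite{Mol} located the freezing threshold. In that range the chain is not even irreducible. Anastos and Frieze \cite{AF} proved irreducibility for $q\ge d/(\ln d-5\ln\ln d)+O(\ln^6d)$. On regular trees the chain is fast down to the same scale \cite{SZ}.

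Mixing results for $\G(n,d/n)$ have stopped at the first scale. Mossel and Sly \cite{MS} showed that a constant number of colors suffices, and Efthymiou \cite{Eft} made this number linear in $d$. Efthymiou, Hayes, \v Stefankovi\v c and Vigoda \cite{EHSV} reached $q\approx1.763d$. Li and Yang \cite{LY} proved polynomial mixing for $q\ge(1+\eta)d$. Independently, Schiller \cite{Sch} proved it for $q\ge d+d^{1/2+\eta}$, with mixing time $n^{2+o_d(1)}$ when $q=O(d)$.

Other algorithms reach the second scale. Galanis and Zhang \cite{GZ} recently gave an edge-insertion sampler for $q\ge d/\ln d$, with total variation error $n^{-\omega(1)}$. Its accuracy cannot be prescribed, and it does not bound the mixing time of Glauber dynamics. For random \emph{regular} graphs, Chen, Wang and Zhang \cite{CWZ} count colorings approximately throughout the replica-symmetric regime. This leaves the following question.
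\begin{center}
\emph{Does Glauber dynamics on $\G(n,d/n)$ stay fast between uniqueness and clustering?}
\end{center}
We show that it does.

\begin{theorem}\label{thm:main}
There are absolute constants $d_0$ and $C$ with the following property. Fix $d\ge d_0$ and an integer $q$ with
\[
\frac{d}{\ln d-13\ln\ln d}\le q\le d^2,
\qquad\text{and put}\qquad
\zeta=\frac{C(\ln d)^2}{\min\{qe^{-d/q},\sqrt d\}}.
\]
With probability $1-o_n(1)$, the graph $G\sim\G(n,d/n)$ is $q$-colorable, $\PGD$ is irreducible, and
\[
T_{\mathrm{rel}}(\PGD)\le n^{1+\zeta},\qquad
\tau_{\mathrm{mix}}(\PGD,\varepsilon)\le n^{1+\zeta}\bigl(n\ln q+\ln(1/\varepsilon)\bigr)
\quad\text{for all }\varepsilon\in(0,1).
\]
\end{theorem}

We always have $\zeta=O((\ln d)^{-10})$, and $\zeta=d^{-\Omega_\eta(1)}$ when $q\ge(1+\eta)d/\ln d$. For $q>d^2$, polynomial mixing is known from \cite{LY}. Together with \cite{AC,Mol}, the theorem therefore places the threshold for polynomial mixing at $q=(1+o_d(1))d/\ln d$.

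\begin{corollary}\label{cor:count}
For $d$ and $q$ as in Theorem \ref{thm:main}, there are a fully polynomial almost uniform sampler and an FPRAS for proper $q$-colorings that are correct, for every accuracy, on a $1-o_n(1)$ fraction of the graphs $G\sim\G(n,d/n)$.
\end{corollary}

\subsection{Proof overview}
When $q<d$, a boundary condition can freeze an arbitrarily large tree. Estimates that hold under every pinning, such as those of \cite{LY}, are then unavailable.

\subsubsection*{First step: paying for bad configurations}
We use the discrete Bochner method \cite{BCDP}, in the form given for colorings by Haqi \cite{Haq} and used by Schiller \cite{Sch}. It gives a spectral gap if every vertex always has many available colors, compared with the smallest adjacency eigenvalue. Chen, Chen, Chen, Yin and Zhang \cite{CCCYZ} used this eigenvalue to pass uniqueness in the hard-core model, and \cite{GJMPPS} gives a Bochner proof of their result.

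For us a vertex may have only one available color. We therefore keep the second-difference terms of the identity, as Chen and Liu \cite{CL} do on stars when $q>\Delta$. These terms are Dirichlet forms of other coloring instances. We show that a function concentrated on a bad local event has large Dirichlet form. This is a version of local uniformity \cite{DF} for arbitrary test functions. It needs one global fact: in \emph{every} coloring of the random graph, most vertices have many available colors.

\subsubsection*{Second step: one color at a time}
The full adjacency matrix has smallest eigenvalue of order $-\sqrt d$, which is too negative for us. However, the cross terms for a color involve only the vertices that can move to that color. We bound the quadratic form on all such vertex sets, using the dyadic argument of Bilu and Linial \cite{BL}. The bound survives slowly varying weights. As in the Combes--Thomas method \cite{CT}, this yields covariance decay on the low-degree part.

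\subsubsection*{Final step: high-degree vertices}
We group the high-degree vertices into levels by growing moats around them, and we control the moats by the counting argument of Goemans and Williamson \cite{GW}. We then release the levels one at a time, in the spirit of multiscale analysis \cite{FS}. Each step is a two-scale variance decomposition \cite{GOVW}. Single clusters are handled by cutting at centroids, as in \cite{LM}.

\subsection{Discussion}
\subsubsection*{The exponent}
An isolated vertex forces $T_{\mathrm{rel}}=\Omega(n)$, so our relaxation bound is optimal up to the factor $n^\zeta$. One would like the mixing time to be $n^{1+o_n(1)}$ in the same range. We do not prove this. The extra factor $n$ comes from converting a spectral gap into a mixing time.

\subsubsection*{The second-order term}
We have not optimized the constant $13$. The ranges in \cite{AF} and \cite{GZ} are slightly larger than ours in the second-order term. We do not determine that term for the mixing threshold.

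\subsection{Organization of this paper}
Section \ref{sec:not} fixes notation. Section \ref{sec:graph} proves the properties of the random graph that we need and defines the levels. Section \ref{sec:bulk} carries out the first two steps, and Section \ref{sec:mix} the last.

\section{Notations}\label{sec:not}

Throughout, $d$ is sufficiently large, $q$ is as in Theorem \ref{thm:main}, and $n$ is sufficiently large in terms of $d$. The letter $C$ denotes absolute constants that may change from line to line. Put
\[
\lambda=\ln d,\qquad D=(1+1/\lambda)d,\qquad s=\tfrac1{20}\min\{qe^{-d/q},\sqrt d\},\qquad \kappa=\lambda^{-2}.
\]
Then $d/q\le\lambda$ and $s\ge\lambda^{12}/20$. We write $N(v)$ for the neighborhood of $v$ in $G$, and $N[v]=N(v)\cup\{v\}$. For a set $S$, we write $N(S)$ for the set of its neighbors outside $S$.

\subsubsection*{List-coloring instances}
An instance $\Phi=(W,\Lambda)$ consists of $W\subseteq V$ and lists $\Lambda_v\subseteq[q]$ for $v\in W$. Let $\Omega_\Phi$ be the set of proper list-colorings of $G[W]$. Expectations and inner products refer to the uniform measure on $\Omega_\Phi$. For $\sigma\in\Omega_\Phi$ and $v\in W$, put
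\[
A_v=\Lambda_v\setminus\sigma(N(v)\cap W),\qquad \ell_v=|A_v|.
\]
A \emph{move} is a pair $(v,a)$ with $a\in A_v\setminus\{\sigma_v\}$. Let $\nabla_{v,a}f(\sigma)=f(\sigma^{v\gets a})-f(\sigma)$ if $(v,a)$ is a move, and $0$ otherwise.

\subsubsection*{Generators and Dirichlet forms}
Let $P_v$ be conditional expectation given all colors except $\sigma_v$. Define
\[
L_v=-\sum_a\nabla_{v,a}=\ell_v(I-P_v),\qquad
\D_v(f)=\ip f{L_vf}=\E[\ell_v(f-P_vf)^2]=\tfrac12\E\sum_a(\nabla_{v,a}f)^2 .
\]
Thus $0\preceq L_v\preceq qI$, and $L_u$ commutes with $L_v$ when $u\not\sim v$. We write $L_S$ and $\D_S$ for the sums over $v\in S\cap W$, and $L$ and $\D$ for the sums over $W$. For positive weights $w$, put $L^w=\sum_vw_vL_v$ and $\D^w=\sum_vw_v\D_v$.

We use two standard facts. The Poincar\'e constant of a product chain is the maximum of the constants of its factors. If all vertex and edge weights of a reversible chain are multiplied by factors in an interval $[x,\theta x]$, its Poincar\'e constant changes by a factor of at most $\theta$.

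\begin{lemma}\label{lem:cov}
Let $M_i$ be positive semidefinite operators such that the kernel of $M=\sum_iM_i$ consists of the constants. Let $M^w=\sum_iw_iM_i$ with $w_i>0$. If $\ip{Mf}{M^wf}\ge\gamma\ip f{M^wf}$ for all $f$, where $\gamma>0$, then
\[
|\Cov(f,g)|\le\gamma^{-1}\ip f{M^wf}^{1/2}\ip g{M^{1/w}g}^{1/2}\qquad\text{for all }f,g.
\]
\end{lemma}
\begin{proof}
Solve $Mu=f-\E f$. Then $\gamma\ip u{M^wu}\le\ip f{M^wu}$, so Cauchy--Schwarz gives $\ip u{M^wu}\le\gamma^{-2}\ip f{M^wf}$. Now apply Cauchy--Schwarz to $\Cov(f,g)=\sum_i\ip u{M_ig}$.
\end{proof}

\section{Random Graph Properties}\label{sec:graph}

\subsection{Edges, colors and degrees}
Let $e(X,Y)$ count the ordered pairs $(u,v)\in X\times Y$ with $u\sim v$.

\begin{lemma}\label{lem:graph}
With probability $1-o_n(1)$, the following hold.
\begin{enumerate}
\item[(a)] Every set $X$ with $|X|\le n/d^2$ spans at most $10|X|$ edges.
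\item[(b)] If $|X|\le|Y|$ and $m=d|X||Y|/n$, then $|e(X,Y)-m|\le C(\sqrt{\lambda m|Y|}+\lambda|Y|)$.
\item[(c)] For every map $\sigma:V\to[q]$, at most $\lambda n/s$ vertices $v$ satisfy $|[q]\setminus\sigma(N(v))|<s$.
\item[(d)] Every connected set $T$ satisfies $\sum_{v\in T:\,\deg v>D}\deg v\le48\lambda^2(\lambda|T|+\ln n)$.
\item[(e)] Every ball of radius $\ln n/(10\lambda)$ contains at most one cycle. At most $\ln\ln n$ vertices lie on cycles of length at most four.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) The expected number of violating sets of size $x$ is at most $(en/x)^x(xd/n)^{10x}\le(e(x/n)^4)^x$. These bounds sum to $o_n(1)$.

(b) If $|Y|<n/(2d^2)$, then $m\le|Y|$, and $e(X,Y)\le40|Y|$ by (a). For each larger value of $|Y|$ there are at most $e^{5\lambda|Y|}$ pairs. The variable $e(X,Y)$ is a sum of independent terms in $[0,2]$, and its mean is within $|Y|$ of $m$. By Bernstein's inequality, each pair fails with probability at most $2e^{-6\lambda|Y|}$.

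(c) Fix $\sigma$ and $v$. The number of colors missing from $N(v)$ is a sum of independent indicators. By convexity its mean is at least $q(1-d/n)^{n/q}\ge19s$. So it is below $s$ with probability at most $e^{-8s}$. Finner's inequality \cite{Fin} says that if each of a family of independent variables affects at most two of the events $B_i$, then $\Pr(\bigcap B_i)\le\prod\Pr(B_i)^{1/2}$. Hence a given set of more than $\lambda n/s$ vertices has the stated property with probability at most $e^{-4\lambda n}$. There are at most $(2q)^n\le e^{3\lambda n}$ choices of $\sigma$ and the set.

(d) Condition on the presence of a given spanning tree on a set $T$ of size $t$. Fix $S\subseteq T$ and $m\ge D|S|$, and let $z=1/(4\lambda)$. The tree contributes at most $2t$ to the degrees, so
\[
\Pr\Bigl(\sum_{v\in S}\deg v\ge m\Bigr)\le\exp\Bigl(-z(m-2t)+\tfrac12d|S|(e^{2z}-1)\Bigr)\le\exp\Bigl(t-\frac m{16\lambda^2}\Bigr).
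\]
The expected number of pairs (tree, $S$) is at most $n(2ed)^t$. Take $m=\max\{D|S|,48\lambda^2(\lambda t+\ln n)\}$ and sum over $t$.

(e) A ball of radius $R$ with two cycles contains a connected subgraph with $x\le4R+1$ vertices and $x+1$ edges. The expected number of these is at most $\sum_xx^2(ed)^xd/n=o_n(1)$. The expected number of cycles of length at most four is bounded in $n$.
\end{proof}

From now on we fix a graph $G$ with these properties. By (b), every set $X$ satisfies
\begin{equation}\label{eq:inside}
\frac{d|X|^2}{2n}-C\lambda|X|\le e(X,X)\le\frac{2d|X|^2}n+C\lambda|X|.
\end{equation}

\subsection{Hubs}
Call a vertex a \emph{seed} if it has degree above $D$ or lies on a cycle of length at most four. Start from the seeds, and repeatedly add a vertex that has at least $20$ neighbors in the current set. Let $H$ be the final set and $U=V\setminus H$. Then $G[U]$ has girth at least five. Every vertex of $U$ has degree at most $D$ and at most $19$ neighbors in $H$.

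A \emph{hub} is a connected component of $G[H]$. A \emph{unit} is a hub or a single vertex of $U$. The \emph{cost} of a unit $y$ is
\[
c(y)=\frac1s\sum_{v\in y}\max\{\deg v,D\}\ \ge\ t_0|y|,\qquad\text{where } t_0=D/s\ge20\sqrt d .
\]
In particular $q^{2|y|}\le e^{c(y)}$. For a union $T$ of units, let $c_H(T)$ be the total cost of the hubs in $T$, and let $|T|$ be its number of vertices.

\begin{lemma}\label{lem:hub}
Every hub has at most $\ln n$ vertices. Every connected union $T$ of units satisfies $c_H(T)\le C\lambda^2(\lambda|T|+\ln n)/s$.
\end{lemma}
\begin{proof}
Suppose that at least half of a component $K$ of the current set consists of seeds. Then (d) and (e) give $D|K|/2\le49\lambda^2(\lambda|K|+\ln n)$, so $|K|\le\ln n$. This applies at the start. Adding one vertex creates a component with at most $D\ln n+1$ vertices. Each added vertex brings $20$ edges, so by (a) at least half of the new component again consists of seeds. By induction this holds for every hub. Thus seeds account for at least half of $c_H(T)$, and (d) and (e) give the second claim.
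\end{proof}

By (a), each hub is $20$-degenerate. Its proper $q$-colorings therefore exist and are connected by single-vertex changes, since degeneracy plus two colors suffice for this \cite{DFFV}.

\subsection{Islands and levels}
Put $t_k=4^kt_0$ and $R_k=\lceil100t_k/\kappa\rceil$. We grow a set of \emph{flat} edges, starting from the set $F_0$ of edges inside hubs. An \emph{island} is a connected component of the graph on $V$ formed by the flat edges. Initially every hub is \emph{pending}. An island is \emph{active} if it contains a pending hub.

For $k=1,2,\dots$, while some hub is pending, perform stage $k$:
\begin{itemize}
\item Run $R_k$ rounds. In each round, every edge with an endpoint in an active island becomes flat. Let $F_k$ be the resulting set of flat edges.
\item In each island whose pending hubs satisfy $\sum c(K)^2\le t_k^2$, give these hubs \emph{level} $k$. They cease to be pending.
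\end{itemize}
The process ends because $t_k\to\infty$. Induction on the rounds shows that
\begin{equation}\label{eq:moat}
\text{a path from a hub of level $k$ with at most $R_k$ edges outside $F_{k-1}$ lies in $F_k$.}
\end{equation}
Let $\rho(x,y)$ be the least number of edges on an $x$--$y$ path that never become flat.

Contract each hub to a point. Process the edges of each round one at a time, and put an edge into a forest $\mathfrak F$ if it joins two different islands. Every island, at every time, spans a subtree of $\mathfrak F$.

\begin{lemma}\label{lem:island}
There is $\Theta=C\lambda^2\ln n/s$ such that the following hold.
\begin{enumerate}
\item[(a)] At every time, the pending hubs of an island have total cost at most $\Theta$. Hence $t_k\le4\Theta$ for every stage $k$ that is performed.
\item[(b)] All vertices $x,y$ satisfy $\operatorname{dist}_G(x,y)\le2\rho(x,y)+C\lambda^2\Theta$.
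\end{enumerate}
\end{lemma}
\begin{proof}
Call a subtree of $\mathfrak F$ \emph{closed} if, whenever it meets an island at some time, it contains all hubs pending in that island at that time. Let $x,y$ lie in one final island. Let $T$ be a minimal closed subtree containing them.

Fix a round, and contract in $T$ the islands present at its start. Every leaf $Y$ of the resulting tree is active or contains $x$ or $y$. Otherwise $T\setminus Y$ would still be closed: earlier islands that meet it are disjoint from $Y$, and hubs pending at later times are not in $Y$. So at most two leaves are inactive, and the degrees of the active nodes sum to at most twice their number. This bounds the number of edges of $T$ that become flat in the round.

During stage $k$, the pending hubs of each active island satisfy $\sum\min\{1,c(K)^2/t_{k-1}^2\}\ge1$. Since $T$ is closed, its number of edges is at most
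\[
2\sum_{\text{hubs }K\subseteq T}\ \sum_{k\ge1}R_k\min\{1,c(K)^2/t_{k-1}^2\}\le C\lambda^2c_H(T).
\]
Hence $|T|\le1+C\lambda^2c_H(T)$.

Now let $x,y$ be in the same component of $G$, with $\rho(x,y)=p$. An optimal path passes through $p+1$ distinct final islands. Joining the corresponding trees gives a connected union $T$ of units that contains $x$ and $y$ and has $|T|\le p+1+C\lambda^2c_H(T)$. Since $s\gg\lambda^5$, Lemma \ref{lem:hub} gives $c_H(T)\le C\lambda^2(\lambda p+\ln n)/s$. Substituting this into the bound on $|T|$ proves (b). Taking $x=y$ in a pending hub proves the first claim of (a). If stage $k\ge2$ is performed, some island had pending cost above $t_{k-1}$, so $t_k\le4\Theta$. For $k=1$ this holds because $n$ is large.
\end{proof}

\begin{lemma}\label{lem:branch}
Let $X$ be an island at the end of stage $k$ in which some hubs receive level $k$. Let $\T$ be the smallest subtree of $\mathfrak F$ containing these hubs. Let $Y$ consist of these hubs and the units of degree at least three in $\T$. Then $\sum_{y\in Y}c(y)^3\le\frac43t_k^3$.
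\end{lemma}
\begin{proof}
All hubs in $X$ have level at most $k$. Those of level $k$ contribute at most $t_k^3$. There are at most $t_k^2/t_0^2$ of them, and they include the leaves of $\T$. So at most $t_k^2/t_0^2$ branch points lie in $U$.

Let $1\le j<k$. At the end of stage $j$, consider the islands that contain a level-$k$ hub of $X$. In each, the pending hubs have $\sum c(K)^2>t_j^2$, and they all receive level $k$ in $X$. So there are at most $t_k^2/t_j^2$ such islands, and none contains a hub of level $j$. Contracting them in $\T$ gives a tree with at most $t_k^2/t_j^2$ leaves. Hence at most this many branch points are hubs of level $j$, and each costs at most $t_j$. The total is at most $t_k^3+\sum_{j=0}^{k-1}t_jt_k^2\le\frac43t_k^3$.
\end{proof}

\section{Covariance Decay on the Low-degree Part}\label{sec:bulk}

A \emph{bulk instance of defect $r$} is an instance with $W\subseteq U$ and $|\Lambda_v|\ge q-r$ for all $v\in W$. In this section, neighborhoods, balls and paths are taken in $G[U]$. Our goal is the following theorem.

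\begin{theorem}\label{thm:bulk}
Let $\Phi$ be a bulk instance of defect $38$. Then $\Omega_\Phi$ is nonempty and connected by moves. If $|\ln w_u-\ln w_v|\le\kappa$ on every edge of $G[W]$, then
\[
|\Cov(f,g)|\le\D^w(f)^{1/2}\,\D^{1/w}(g)^{1/2}\qquad\text{for all }f,g.
\]
\end{theorem}

\subsection{Bad local events are expensive}
Fix a bulk instance of defect $40$ with $\Omega_\Phi\ne\emptyset$. We do not assume that it is connected. Call $v\in U$ \emph{poor} if fewer than $s$ colors are missing from $\sigma(N(v)\cap W)$. Here $v$ need not belong to $W$. If $v\in W$ is not poor, then $\ell_v\ge s-40\ge s/2$.

\begin{lemma}\label{lem:poor}
For every $v\in U$ and every $\omega:\Omega_\Phi\to\mathbb R$,
\[
\E[\omega^2\one\{v\text{ poor}\}]\le d^{-6}\E\omega^2+\frac{20\lambda^2}s\D(\omega).
\]
\end{lemma}
\begin{proof}
Call $u$ \emph{exposed} if it is poor and has at most $q/\lambda$ poor neighbors. Let $\chi$ be an indicator determined by the colors outside $N(u)$. We first show that
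\begin{equation}\label{eq:exposed}
\E[\omega^2\chi\one\{u\text{ exposed}\}]\le2e^{-s/4}\E[\omega^2\chi]+\frac4s\D_{N(u)}(\omega).
\end{equation}
There are no triangles. So the colors outside $N(u)$ determine which neighbors of $u$ are poor, and they determine $A_x$ for $x\in N(u)\cap W$. Condition on these colors, and suppose that $u$ has at most $q/\lambda$ poor neighbors. Condition also on the colors of the poor neighbors, and let $Q$ be the set of colors that they do not use.

The remaining vertices $x\in N(u)\cap W$ have independent uniform colors in $A_x$, with $\ell_x\ge s/2$. By Jensen's inequality, the expected number of colors missing from $N(u)$ is at least
\[
|Q|\exp\Bigl(\frac1{|Q|}\sum_x\ell_x\ln(1-1/\ell_x)\Bigr)\ge|Q|\exp\Bigl(-\frac{D(1+4/s)}{|Q|}\Bigr)\ge\frac{qe^{-d/q}}{10}\ge2s.
\]
Here we used $|Q|\ge(1-1/\lambda)q$ and $d/q\le\lambda$. Empty-bin indicators are negatively associated, so they obey the Chernoff bound \cite{DR}. Thus $u$ is poor with conditional probability at most $e^{-s/4}$.

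Let $\bar\omega$ be the conditional mean, so that $\omega^2\le2\bar\omega^2+2(\omega-\bar\omega)^2$. By independence, the conditional variance of $\omega$ is at most the conditional mean of $\sum_x(\omega-P_x\omega)^2\le\frac2s\sum_x\ell_x(\omega-P_x\omega)^2$. This proves \eqref{eq:exposed}.

Next consider the subgraph induced by the poor vertices. Let $T=T(\sigma)$ be the union of its components that meet $N[v]$. Extending $\sigma$ arbitrarily to $V$ and using Lemma \ref{lem:graph}(c), we get $|T|\le\lambda n/s$. By \eqref{eq:inside}, $e(T,T)\le q|T|/(2\lambda)$. Hence at least half of the vertices of $T$ are exposed.

Let $B_u$ be the ball of radius two around $u$. Let $\chi_u$ indicate that there is a path from $v$ to $B_u$, possibly of length zero, whose internal vertices are poor and lie outside $B_u$. This indicator is determined by the colors outside $N(u)$. If $u\in T$, then $\chi_u=1$. If $\chi_u=1$, then $u$ is within distance three of $T\cup\{v\}$. Summing \eqref{eq:exposed} over $u$ therefore gives
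\[
\tfrac12\E[\omega^2|T|]\le4e^{-s/4}D^3\,\E[\omega^2(|T|+1)]+\frac{4D}s\D(\omega).
\]
Since $4e^{-s/4}D^3\le1/4$, it follows that
\[
\E[\omega^2|T|]\le16e^{-s/4}D^3\,\E\omega^2+\frac{16D}s\D(\omega).
\]
If $v$ is poor, then either $v$ is exposed or $|T|>q/\lambda$. Bound the first event by \eqref{eq:exposed}, and the second by the last display and Markov's inequality. As $q/\lambda\ge d/\lambda^2$, the lemma follows.
\end{proof}

The second bad event is that many neighbors of a vertex could take a color, but none does. Put $b=s/\lambda^3$ and $r_x=\ell_x+b$. Say that $x$ has \emph{class} $j$ if $2^j\le r_x<2^{j+1}$. Since $b\le r_x\le2d^2$, there are at most $3\lambda$ classes. For $v\in U$ and a color $a$, let $J_j$ be the set of $x\in N(v)\cap W$ of class $j$ with $a\in A_x$. Define
\[
\xi_{v,a}=\sum_j|J_j|\,\one\{|J_j|\ge\lambda^22^{j-1}\text{ and no vertex of $J_j$ has color }a\}.
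\]

\begin{lemma}\label{lem:crowd}
For all $v$, $a$ and $\omega$, we have $\E[\omega^2\xi_{v,a}]\le4\D_{N(v)}(\omega)+d^{-8}\E\omega^2$.
\end{lemma}
\begin{proof}
Condition on the colors outside $N(v)$, which fixes the sets $J_j$. Let $J=J_j$ have size $k\ge\lambda^22^{j-1}$. Let $m$ count the vertices of $J$ with color $a$, and put $\Psi=1+2^{-m}$.

We use $\Psi$ as a Lyapunov function. For $\theta>0$ we have $(x-y)^2\ge(1-\theta)x^2+(1-1/\theta)y^2$. Apply this to each move $\sigma\to\sigma'$ in $J$, with $\theta=\Psi(\sigma')/\Psi(\sigma)$. This gives $\D_J(\omega)\ge\E[\omega^2L_J\Psi/\Psi]$. Also
\[
L_J\Psi=2^{-m}\Bigl(\frac{k-m}2-\sum_{x\in J:\,\sigma_x=a}(\ell_x-1)\Bigr)\ge2^{-m}\Bigl(\frac k2-2^{j+1}m\Bigr).
\]
The right side is negative only if $m>\lambda^2/8$, and then it is at least $-d^{-9}$. Hence $L_J\Psi/\Psi\ge\frac k4\one\{m=0\}-d^{-9}$. Sum over the disjoint sets $J_j$ and remove the conditioning.
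\end{proof}

\subsection{The quadratic form for one color}
Let $S\subseteq U$, and let $r:S\to[b,2d^2]$ be arbitrary. Put $S_j=\{v\in S:2^j\le r_v<2^{j+1}\}$ and $k_j(v)=|N(v)\cap S_j|$. For $v\in S$, call $(v,j)$ \emph{heavy} if $k_j(v)>\lambda^22^j$. Let $h(v)$ be the sum of $k_j(v)$ over the heavy pairs $(v,j)$, and let $Z=\{v\in S:h(v)>0\}$.

\begin{lemma}\label{lem:form}
Let $\theta_{uv}=\theta_{vu}\in[1,1+\kappa^2]$. For every $z\in\mathbb R^S$, with the sum on the left over ordered pairs,
\[
\sum_{u\sim v}\theta_{uv}z_uz_v\ge-\sum_{u\in S}z_u^2\Bigl(\frac{r_u}8+\frac{4\lambda^2}b\sum_{v\in N(u)\cap S}h(v)+\frac{d^4|Z|}n\Bigr).
\]
\end{lemma}
\begin{proof}
The left side is at least $-2D\|z\|^2$, so we may assume $|Z|<n/d^2$. The set $S_j\setminus Z$ induces a graph of maximum degree at most $\lambda^22^j$. By \eqref{eq:inside},
\begin{equation}\label{eq:class}
d|S_j|/n\le C\lambda^22^j .
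\end{equation}
Write $\|z\|_r^2=\sum_ur_uz_u^2$.

Call an edge $uv$ heavy if, for some orientation, $u\in S_j$ and $(v,j)$ is heavy. Such an edge contributes at least
\[
-4|z_uz_v|\ge-\frac{r_v}{\lambda^2k_j(v)}z_v^2-\frac{4\lambda^2k_j(v)}bz_u^2 .
\]
The first terms sum to at least $-3\|z\|_r^2/\lambda$. The second terms are covered by the middle term in the statement.

For the other edges, use $2|z_uz_v|\le z_u^2r_u/r_v+z_v^2r_v/r_u$. This shows that their sum of $|z_uz_v|$ is at most $3\lambda^3\|z\|_r^2$. Replacing $\theta_{uv}$ by $1$ on them thus costs at most $3\|z\|_r^2/\lambda$.

Let $S_{ij}=\{u\in S_i:(u,j)\text{ is not heavy}\}$. The edges that are not heavy are exactly the edges between $S_{ij}$ and $S_{ji}$, over all $i,j$. Take $X\subseteq S_{ij}$ and $Y\subseteq S_{ji}$, say with $|X|\le|Y|$. By \eqref{eq:class}, both $e(X,Y)$ and $m=d|X||Y|/n$ are at most $C\lambda^22^j|X|$. Combine this with Lemma \ref{lem:graph}(b), using $\min\{x,y\}\le\sqrt{xy}$:
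\[
|e(X,Y)-m|\le C\sqrt{\lambda^32^j|X||Y|}\le\beta_{ij}\sqrt{|X||Y|},\qquad\beta_{ij}=C\sqrt{\lambda^32^{i+j}/b}.
\]

Let $B_{ij}$ be the $S_{ij}\times S_{ji}$ matrix with entries $\one\{u\sim v\}-d/n$. We claim that $\|B_{ij}\|\le C\lambda\beta_{ij}$. Split unit vectors $x,y$ into pieces $x_p,y_p$ whose nonzero entries have absolute value in $(2^{p-1},2^p]$. The positive and negative parts of $2^{-p}x_p$ are convex combinations of indicators of subsets of its support, and likewise for $y$. So $|x_p^{\mathsf T}B_{ij}y_{p'}|\le16\beta_{ij}\|x_p\|\|y_{p'}\|$. The pairs with $|p-p'|\le\log_2d+1$ therefore contribute at most $C\lambda\beta_{ij}$. For the other pairs, $|x_uy_v|\le(x_u^2+y_v^2)/d$. The absolute row and column sums of $B_{ij}$ are at most $3d$, so these pairs contribute at most $6$. This proves the claim.

By Cauchy--Schwarz over the classes, the forms $B_{ij}$ together contribute at most
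\[
C\lambda^2\sqrt{\lambda^3/b}\,\|z\|_r^2\le C\|z\|_r^2/\lambda
\]
in absolute value. What remains is $\frac dn\sum_{i,j}(\sum_{S_{ij}}z)(\sum_{S_{ji}}z)$. It differs from the nonnegative number $\frac dn(\sum_Sz)^2$ only through pairs with an endpoint in $Z$. These contribute at most $2d\sqrt{|Z|/n}\,\|z\|^2\le2\|z\|^2$. All losses other than the middle term thus total at most $C\|z\|_r^2/\lambda\le\|z\|_r^2/8$.
\end{proof}

\subsection{The Bochner inequality}
\begin{proof}[Proof of Theorem \ref{thm:bulk}]
Assume first that $\Omega_\Phi\ne\emptyset$. We show that
\begin{equation}\label{eq:bochner}
\ip{Lf}{L^wf}\ge\D^w(f).
\end{equation}
Call two moves $(u,a')$ and $(v,a)$ \emph{compatible} if $u\ne v$, and $a\ne a'$ in the case $u\sim v$. Define
\[
\nu_v=\E\sum_a(\nabla_{v,a}f)^2,\qquad
\alpha_v=\E\sum_a\ell_v(\nabla_{v,a}f)^2,\qquad
\beta_v=\tfrac12\E\sum_{a,y}(\nabla_y\nabla_{v,a}f)^2 .
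\]
In $\beta_v$, the sum is over moves $(v,a)$ and moves $y$ compatible with them.

Two compatible moves $x,y$ span a square of colorings. The sum of $\nabla_xf\,\nabla_yf$ over its four corners is $(\nabla_y\nabla_xf)^2$. Also $\|L_vf\|^2=\alpha_v/2$. We obtain the weighted Bochner identity (compare \cite{BCDP,Haq})
\begin{equation}\label{eq:identity}
\ip{Lf}{L^wf}=\frac12\sum_vw_v(\alpha_v+\beta_v)+\sum_a\E\sum_{u\sim v}w_v\nabla_{u,a}f\,\nabla_{v,a}f .
\end{equation}

Fix $u\in W$ and distinct colors $a,a'\in\Lambda_u$. Form $\Phi'$ by deleting $u$ and removing $a$ and $a'$ from the lists of its neighbors. This is a bulk instance of defect $40$. Its colorings correspond to the $\sigma\in\Omega_\Phi$ with $\sigma_u=a'$ and $a\in A_u$. Its moves are those compatible with $(u,a)$. View $\omega=\nabla_{u,a}f$ as a function on $\Omega_{\Phi'}$, and mark quantities in $\Phi'$ with a prime. Summing over $(a,a')$ with weights $|\Omega_{\Phi'}|/|\Omega_\Phi|$ turns $\E'\omega^2$ into $\nu_u$, and $\D'(\omega)$ into $\beta_u$.

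Apply Lemma \ref{lem:poor} to $\Phi'$ and the vertex $u$. Since $\ell_u\ge s/2$ when $u$ is not poor, we get $\nu_u\le\frac2s\alpha_u+d^{-6}\nu_u+\frac{20\lambda^2}s\beta_u$. Hence
\begin{equation}\label{eq:diag}
b\nu_u\le(\alpha_u+\beta_u)/8 .
\end{equation}

For each $\sigma$ and $a$, apply Lemma \ref{lem:form} with
\[
S=\{v:(v,a)\text{ is a move}\},\quad r_v=\ell_v+b,\quad z_v=\sqrt{w_v}\,\nabla_{v,a}f,\quad\theta_{uv}=\cosh\bigl(\tfrac12\ln(w_u/w_v)\bigr).
\]
We bound the resulting charge to $u\in S$, working in $\Phi'$. Let $v\in S\setminus\{u\}$. No neighbor of $v$ has color $a$. Since the girth is at least five, at most one neighbor of $v$ lies in $N[u]$. The other neighbors have the same available colors in $\Phi$ and $\Phi'$. So $|J_j'|\ge k_j(v)-1$, and therefore $h(v)\le2\xi'_{v,a}$. Set $h=0$ outside $S$.

The sets $N(v)\setminus\{u\}$ for $v\in N(u)$ are disjoint, and $|Z|\le1+\sum_{v\ne u}h(v)$. Lemma \ref{lem:crowd} gives
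\begin{align*}
\E'\Bigl[\omega^2\sum_{v\in N(u)}h(v)\Bigr]&\le8\D'(\omega)+2Dd^{-8}\E'\omega^2,\\
\E'[\omega^2|Z|]&\le8D\,\D'(\omega)+(1+2nd^{-8})\E'\omega^2 .
\end{align*}
Thus the last sum in \eqref{eq:identity} is at least $-\sum_uw_u\bigl((\alpha_u+b\nu_u)/8+\beta_u/8+\nu_u\bigr)$. By \eqref{eq:diag},
\[
\ip{Lf}{L^wf}\ge\sum_uw_u(3b-b/8-1)\nu_u\ge\D^w(f).
\]
This proves \eqref{eq:bochner}. By Lemma \ref{lem:cov}, the covariance bound holds whenever $\Omega_\Phi$ is nonempty and connected.

We prove these two properties by induction on $|W|$, the case $W=\emptyset$ being trivial. Fix $x\in W$ and let $\Phi^-$ be $\Phi$ with $x$ deleted. By induction, $\Omega_{\Phi^-}$ is nonempty and $\Var\le\D$ on it. Lemma \ref{lem:poor} with $\omega=1$ shows that $x$ is not poor in some coloring of $\Phi^-$. That coloring extends, so $\Omega_\Phi\ne\emptyset$.

Suppose that $\Omega_\Phi$ has two or more components. Their projections to $\Omega_{\Phi^-}$ are disjoint. Choose a component $\mathcal C$ whose projection has an indicator $\varphi$ with $\E\varphi\le1/2$. Lemma \ref{lem:poor} with $\omega=\one_{\mathcal C}$ shows that $x$ is poor in at most $d^{-6}|\mathcal C|$ colorings of $\mathcal C$. A move of $\Phi^-$ can leave the projection only if it is at a neighbor of $x$ and takes the only color available to $x$. In that case $x$ is poor. Since $|\mathcal C|$ is at most $q$ times the size of its projection,
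\[
\D(\varphi)\le Dq^2d^{-6}\,\E\varphi<\tfrac12\E\varphi\le\Var(\varphi).
\]
This contradicts $\Var\le\D$.
\end{proof}

Taking $\omega=1$ in Lemma \ref{lem:poor} also gives, in every bulk instance of defect $38$,
\begin{equation}\label{eq:marginal}
\Pr(v\text{ poor})\le d^{-6}\quad(v\in U),\qquad\Pr(\sigma_v=a)\le2/s\quad(v\in W).
\end{equation}

\section{Rapid Mixing of Glauber Dynamics}\label{sec:mix}

\subsection{Preliminaries}
An instance has \emph{level $k$} if the following hold:
\begin{itemize}
\item $W$ is a union of units and contains no hub of level above $k$;
\item every $v\in W\cap H$ has list $[q]$;
\item every $v\in W\cap U$ has $|\Lambda_v|\ge q-|N(v)\cap(H\setminus W)|$.
\end{itemize}
This class is closed under deleting a unit and under conditioning on the colors of a hub. An instance of level $0$ is a bulk instance of defect $19$. By Theorem \ref{thm:bulk}, every proper coloring of $G[W\cap H]$ extends to $W$.

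Weights $w$ are \emph{$k$-admissible} if $|\ln w_u-\ln w_v|\le\kappa$ on all edges of $G[W]$, and $w_u=w_v$ on those that lie in $F_k$.

\begin{proposition}\label{prop:level}
For every instance of level $k$ and all $k$-admissible weights,
\[
|\Cov(f,g)|\le e^{120t_k}\,\D^w(f)^{1/2}\,\D^{1/w}(g)^{1/2}.
\]
\end{proposition}

Here $k$ ranges from $0$ to the last stage performed. We argue by induction, and Theorem \ref{thm:bulk} gives the case $k=0$. In the next two subsections, $k\ge1$ and the proposition is assumed at level $k-1$, where its constant is $e^{30t_k}$.

\subsection{One cluster}
The hubs of level $k$ in an island may have total cost far above $t_k$. The next lemma shows that only $t_k$ matters.

\begin{lemma}\label{lem:cluster}
Suppose that the level-$k$ hubs of an instance of level $k$ all lie in one island $X$ of $F_k$. Let $S$ be their union. Every function $\varphi$ of $\sigma_S$ satisfies $\Var(\varphi)\le e^{50t_k}\D_S(\varphi)$.
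\end{lemma}
\begin{proof}
Let $S'\subseteq S$ and $W'\subseteq W\setminus S$ be unions of units. Let $\sigma,\tau$ be proper colorings of $G[S']$ that differ in at most one vertex. Let $Z(\sigma,\tau)$ count the list-colorings of $G[W']$ that conflict with neither. Let $\Gamma(S',W')$ be the least $\Gamma$ such that, for all $\varphi$,
\[
\min_{x\in\mathbb R}\sum_\sigma Z(\sigma,\sigma)(\varphi(\sigma)-x)^2\le\Gamma\sum_{\{\sigma,\tau\}}Z(\sigma,\tau)(\varphi(\sigma)-\varphi(\tau))^2 .
\]
We must bound $\Gamma(S,W\setminus S)$. We use two operations.

\smallskip\noindent\textbf{Cutting.} For every unit $y$,
\begin{equation}\label{eq:cut}
\Gamma(S',W')\le e^{6c(y)}\max\{e^{c(y)},\Gamma(S'\setminus y,W'\setminus y)\}.
\end{equation}
To see this, note that in all counts below each vertex of $H$ forbids at most two colors to its neighbors. After conditioning on the hubs in $W'$, we thus have a bulk instance of defect $38$, and \eqref{eq:marginal} applies. Avoiding conflicts with one or two colorings of a hub $K$ imposes at most $2s\,c(K)$ constraints, each forbidding one color at one vertex. Imposing them one at a time multiplies the count by a factor in
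\begin{equation}\label{eq:avoid}
[(1-2/s)^{2s\,c(K)},1]\subseteq[e^{-5c(K)},1].
\end{equation}

If $y\subseteq W'$ is a hub, its presence therefore multiplies each $Z$ by a factor in $[e^{-5c(y)},q^{|y|}]$. If $y\in W'\cap U$, the factor is the expected number of colors available to $y$, which lies in $[1/2,q]$. In both cases \eqref{eq:cut} follows by perturbing the weights.

If $y\subseteq S'$, then \eqref{eq:avoid} compares the chain with a product chain. One factor is the chain for $(S'\setminus y,W')$. The other is the chain with unit weights on the proper colorings of $y$. This factor is connected and has at most $q^{|y|}$ states. Joining each pair of states by a path bounds its Poincar\'e constant by $q^{2|y|}\le e^{c(y)}$. This proves \eqref{eq:cut}.

\smallskip\noindent\textbf{Splitting.} Put $\rho_0=\ln n/(30\lambda)$ and $\mathcal R=\{x:\rho(x,X)\le\rho_0\}$. Suppose that $S'$ is partitioned into unions of hubs $S'_i$, and that no path inside $\mathcal R\cap(S'\cup W')$ joins two different parts. Then
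\begin{equation}\label{eq:split}
\Gamma(S',W')\le2\max_i\Gamma(S'_i,W').
\end{equation}
Indeed, work in the instance of level $k-1$ on $W'$. Let $g_i$ indicate that there is no conflict with $\sigma$ or $\tau$ on $S'_i$. It depends only on the colors in $N(S'_i)\subseteq X$. A path in $G[W']$ from $N(S'_i)$ to another $N(S'_j)$ must leave $\mathcal R$, so it has more than $\rho_0$ edges outside $F_{k-1}$.

Let $\delta(v)$ be the least number of edges outside $F_{k-1}$ on a path in $G[W']$ from $N(S'_i)$ to $v$. The weights $w_v=\exp(\kappa\min\{\delta(v),\rho_0\})$ are $(k-1)$-admissible. The induction hypothesis gives
\[
\Bigl|\Cov\Bigl(g_i,\prod_{j>i}g_j\Bigr)\Bigr|\le e^{30t_k}\,q\,|N(S)|\,e^{-\kappa\rho_0/2}.
\]
By Lemma \ref{lem:island}(a), we have $t_k\le4\Theta$ and $|N(S)|\le s\Theta$, and there are at most $\Theta$ parts. By \eqref{eq:avoid}, $\prod_i\E g_i\ge e^{-5\Theta}$. Now $\Theta\le C\lambda^{-10}\ln n$, whereas $\kappa\rho_0=\lambda^{-3}\ln n/30$. Hence $\E\prod_ig_i=(1+o_n(1))\prod_i\E g_i$. After normalization, all weights are within a factor $1+o_n(1)$ of those of the product chain. This proves \eqref{eq:split}.

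\smallskip\noindent\textbf{Recursion.} By Lemmas \ref{lem:island}(b) and \ref{lem:graph}(e), the connected set $\mathcal R$ contains at most one cycle. Take $\T$ and $Y$ from Lemma \ref{lem:branch}. Extend $\T$ to a spanning tree of $\mathcal R$ with its hubs contracted. At most one edge is left over. If there is one, it has an endpoint in $U$, and we first cut that endpoint. All remaining paths in $\mathcal R$ then follow the spanning tree.

For a subtree $\T'$ of $\T$, define its mass as $m=\sum_{y\in Y\cap\T'}c(y)^3$. We claim that $\Gamma(S',W')\le\exp(40m^{1/3})$ whenever $S'$ lies in $\T'$ and $W'$ omits the endpoint just cut. This is trivial if $S'=\emptyset$.

Otherwise, some $y\in Y\cap\T'$ leaves only components of mass at most $m/2$ when removed. This is the usual centroid, which can be taken in $Y$ because all other units have degree at most two. Cut $y$, and split $S'\setminus y$ along the components of $\T'-y$. Since $c(y)\le m^{1/3}$, induction with \eqref{eq:cut} and \eqref{eq:split} gives
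\[
\Gamma(S',W')\le\exp\bigl(7m^{1/3}+40(m/2)^{1/3}\bigr)\le\exp(40m^{1/3}).
\]
Finally, Lemma \ref{lem:branch} gives $\ln\Gamma(S,W\setminus S)\le7t_0+40(4/3)^{1/3}t_k\le50t_k$.
\end{proof}

\subsection{Releasing one level}
\begin{proof}[Proof of Proposition \ref{prop:level}]
Let $S$ be the union of the level-$k$ hubs in $W$. A \emph{flat component} is a component of the graph on $W$ formed by the edges of $F_k$. Partition $S$ into clusters $S_i$ according to flat components. The flat component of $S_i$ contains $N(S_i)\cap W$, and $w$ has a constant value $w_i$ on it.

Let $\Pi=\E[\,\cdot\mid\sigma_S]$. On functions of $\sigma_S$, define $M_i=\Pi L_{S_i}$ and $M=\sum_iM_i$. The generator $M_i$ changes only $\sigma_{S_i}$, and $\ip\varphi{M_i\varphi}=\D_{S_i}(\varphi)$. Given the other clusters, Lemma \ref{lem:cluster} says that $M_i$ has spectral gap at least $\gamma=e^{-50t_k}$. Hence $M$ is irreducible, and
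\begin{equation}\label{eq:fiber}
\|M_i\varphi\|^2\ge\gamma\,\D_{S_i}(\varphi).
\end{equation}

Conditioning on $\sigma_S$ gives an instance of level $k-1$. Mark its covariances and Dirichlet forms with a tilde. Fix a function $\varphi$ of $\sigma_S$ and put $g_i=L_{S_i}\varphi$. Given $\sigma_S$, the functions $g_i$ depend on the disjoint sets $N(S_i)\cap W$. Since $c_H(S_i)\le t_k^2/t_0$,
\begin{equation}\label{eq:local}
\E\,\widetilde\D(g_i)\le q|N(S_i)|\,\|g_i\|^2\le q^2|N(S_i)||S_i|\,\D_{S_i}(\varphi)\le e^{t_k}\D_{S_i}(\varphi).
\end{equation}

\smallskip\noindent\textbf{Different clusters are almost orthogonal.}
Let $\delta(v)$ be the least number of edges outside $F_{k-1}$ on a path in $G[W]$ from $S$ to $v$. Put $\psi(v)=\max\{R_k-\delta(v),0\}$. By \eqref{eq:moat}, if $\psi(v)>0$, then $v$ lies in the flat component of a cluster and all edges at $v$ are in $F_k$.

Choose independent uniform signs $\epsilon_i$. Put $w'_v=w_ve^{\kappa\epsilon_i\psi(v)}$ on the flat component of $S_i$, and $w'_v=w_v$ elsewhere. On edges of $F_k$ only the new factor varies, and on other edges that factor equals $1$. So $w'$ is $(k-1)$-admissible. Also $\psi\ge R_k-1$ on $N(S_i)\cap W$. The induction hypothesis with weights $w'$ gives
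\begin{align*}
\sum_{i\ne j}w_j\widetilde\Cov(g_i,g_j)
&=4\,\E_\epsilon\,\widetilde\Cov\Bigl(\sum_{\epsilon_i=-1}g_i,\sum_{\epsilon_j=1}w_jg_j\Bigr)\\
&\le2e^{30t_k-\kappa(R_k-1)}\sum_iw_i\widetilde\D(g_i).
\end{align*}
By \eqref{eq:local} and $\kappa R_k\ge100t_k$, the expectation of this is at most $\frac\gamma2\ip\varphi{M^w\varphi}$.

Different clusters are not adjacent, so $L_{S_i}$ and $L_{S_j}$ commute and $\ip{g_i}{g_j}\ge0$. Therefore
\[
\ip{M_i\varphi}{M_j\varphi}=\ip{g_i}{g_j}-\E\,\widetilde\Cov(g_i,g_j)\ge-\E\,\widetilde\Cov(g_i,g_j)\qquad(i\ne j).
\]
Together with \eqref{eq:fiber}, this gives $\ip{M\varphi}{M^w\varphi}\ge\frac\gamma2\ip\varphi{M^w\varphi}$. By Lemma \ref{lem:cov},
\begin{equation}\label{eq:coarse}
|\Cov(\Pi f,\Pi g)|\le\frac2\gamma\ip{\Pi f}{M^w\Pi f}^{1/2}\ip{\Pi g}{M^{1/w}\Pi g}^{1/2}.
\end{equation}

\smallskip\noindent\textbf{Returning to single-site forms.}
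Take $\varphi=\Pi f$. Then
\[
\ip\varphi{M^w\varphi}=\sum_iw_i\ip f{L_{S_i}\varphi}-\E\,\widetilde\Cov\Bigl(f,\sum_iw_ig_i\Bigr).
\]
Bound the first term by Cauchy--Schwarz. Bound the second by the induction hypothesis with weights $w$, followed by \eqref{eq:local}. This yields
\[
\ip\varphi{M^w\varphi}^{1/2}\le(1+e^{31t_k})\,\D^w(f)^{1/2}.
\]
The same bound holds for $g$ with weights $1/w$. Finally, $\Cov(f,g)=\E\,\widetilde\Cov(f,g)+\Cov(\Pi f,\Pi g)$. By the induction hypothesis and \eqref{eq:coarse}, the proposition holds with constant
\[
e^{30t_k}+2e^{50t_k}(1+e^{31t_k})^2\le e^{120t_k}.\qedhere
\]
\end{proof}

\subsection{Mixing, sampling and counting}
\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $k$ be the last stage, or $0$ if there is none. The instance with $W=V$ and full lists has level $k$, so $G$ is $q$-colorable. Apply Proposition \ref{prop:level} with $w\equiv1$, and use $t_k\le4\Theta$ and $\ell_v\le q$:
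\[
\Var(f)\le e^{480\Theta}\D(f)\le qn\,e^{480\Theta}\ip f{(I-\PGD)f}.
\]
Thus $\PGD$ is irreducible. Since $\Theta=C\lambda^2\ln n/s$, its relaxation time is at most $n^{1+\zeta}$ for a suitable constant in $\zeta$.

The kernel $\PGD=\frac1n\sum_vP_v$ is positive semidefinite, and every coloring has mass at least $q^{-n}$. The standard bound $\tau_{\mathrm{mix}}(\varepsilon)\le\lceil T_{\mathrm{rel}}\ln(1/(\varepsilon\mu_{\min}))\rceil$ \cite{LP} completes the proof, with the rounding absorbed into $\zeta$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:count}]
The same proof applies to $G[W]$ for every $W\supseteq H$. Compute $H$. Each hub has at most $\ln n$ vertices, so exhaustive search finds and counts the colorings of $G[H]$ in polynomial time.

Now add the vertices of $U$ one at a time. By \eqref{eq:marginal}, applied after conditioning on $H$, a uniform coloring of the current graph extends to the next vertex with probability at least $1-d^{-6}$. Repeated approximate sampling therefore supplies a starting state for the next graph, and finally for $G$. This gives the sampler.

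The ratio of consecutive counts is the expected number of colors available to the new vertex. This variable lies in $[0,q]$ and has mean at least $1/2$. The usual product of sample means \cite{JVV} gives the FPRAS.
\end{proof}

\end{document}
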